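\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{de}[theo]{Definition}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}

\title{A spectral theorem for the Heegaard Floer homology of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glue two handlebodies of genus $g\ge 2$ by the position at time $n$ of a random walk on the mapping class group. We prove that the dimension of the Heegaard Floer homology of the resulting manifold grows at a deterministic exponential rate. This rate also governs a Floer-theoretic stretching factor of the gluing map, and it is strictly larger than the growth rate of the order of the first homology group. In particular, a random 3-manifold is an L-space only with exponentially small probability.

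The main tool is an inequality which bounds the Floer homology of a manifold split along a surface in terms of finitely many handlebody fillings of the two sides. It provides a submultiplicative norm on the mapping class group, to which methods from random matrix products can be applied.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The norm of a product of $n$ independent random matrices grows at a deterministic exponential rate, by a theorem of Furstenberg and Kesten \cite{FK}. Guivarc'h \cite{Gui} showed, under irreducibility assumptions, that the spectral radius grows at the same rate.

Both statements have counterparts for surfaces. Let $S$ be a closed oriented surface of genus $g\ge 2$. Let $\Phi_n=s_1\cdots s_n$ be the random walk on $\Mod(S)$ whose increments $s_i$ are independent with law $\mu$. For nonelementary $\mu$ with finite support, Karlsson \cite{Kar} proved that lengths of curves grow along the walk at a deterministic rate $\lambda>1$, where $\log\lambda$ is the drift in Teichm\"uller space. Dahmani and Horbez \cite{DH} proved the corresponding spectral theorem: the stretching factors satisfy $\lambda(\Phi_n)^{1/n}\to\lambda$ almost surely. A finite first moment is in fact enough \cite{BCK}.

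The present paper proves theorems of this kind for Heegaard Floer homology, and uses them to decide whether a typical 3-manifold is an L-space.

\paragraph*{Random 3-manifolds.}
Fix two handlebodies $H$ and $H'$ with boundary $S$, and let $Y_n$ be the closed manifold obtained by gluing them by $\Phi_n$. This model is due to Dunfield and Thurston \cite{DT}. We call $\mu$ \emph{admissible} if its support generates, as a semigroup, a finite index subgroup of $\Mod(S)$.

Under suitable assumptions on $\mu$, the manifold $Y_n$ is typically hyperbolic \cite{Mah}, and its volume grows linearly \cite{Via}. It is typically a rational homology sphere whose first homology has exponentially large order \cite{DT,Kow,BBG}.

Let $\HF$ denote the Heegaard Floer homology of Ozsv\'ath and Szab\'o, with coefficients in $\mathbb F_2$. Every rational homology sphere satisfies $\dim\HF(Y)\ge |H_1(Y;\mathbb Z)|$, and $Y$ is an \emph{L-space} when equality holds. The L-space conjecture \cite{BGW,Juh} predicts, for irreducible $Y$, that strict inequality is equivalent to the existence of a cooriented taut foliation, and to left-orderability of $\pi_1(Y)$. Both alternatives are common among small manifolds: almost half of the manifolds in Dunfield's census \cite{Dun} are L-spaces. To our knowledge, it was not known which alternative is typical for $Y_n$.

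\begin{theo}\label{main}
Let $\mu$ be an admissible probability measure on $\Mod(S)$. There exists $c>0$ such that for all large $n$, with probability at least $1-e^{-cn}$, the manifold $Y_n$ is a rational homology sphere and
$$\dim\HF(Y_n)\ \ge\ e^{cn}\,|H_1(Y_n;\mathbb Z)|.$$
In particular, almost surely, only finitely many of the manifolds $Y_n$ are L-spaces.
\end{theo}

No moment assumption is needed in Theorem \ref{main}.

\paragraph*{The spectral theorem.}
We define the \emph{Floer stretching factor} of $\varphi\in\Mod(S)$ by
$$\lambda_{HF}(\varphi):=\sup_{X,Y}\ \limsup_{j\to+\infty}\ \big(\dim\HF(X\cup_{\varphi^j}Y)\big)^{1/j},$$
where $X$ and $Y$ range over all handlebodies with boundary $S$. This is a conjugacy invariant, and we will see that it is finite. Related growth rates, defined from bimodules or categories, appear in \cite{LOT13,DHKK}.

\begin{theo}\label{spectral}
Let $\mu$ be an admissible probability measure on $\Mod(S)$ with finite first moment for a word metric. There are constants $L_H$ and $L_{HF}$, which depend only on $\mu$, such that almost surely
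$$\lim_{n\to+\infty}\frac1n\log\dim\HF(Y_n)=\lim_{n\to+\infty}\frac1n\log\lambda_{HF}(\Phi_n)=L_{HF}$$
and
$$\lim_{n\to+\infty}\frac1n\log|H_1(Y_n;\mathbb Z)|=L_H.$$
They satisfy $0\le L_H<L_{HF}\le g\log\lambda$.
\end{theo}

The statement about $H_1$ belongs to the theory of random matrix products (compare \cite{BBG}), and is included for comparison. Together with the theorem of Dahmani and Horbez, Theorem \ref{spectral} gives
$$\dim\HF(Y_n)=\lambda(\Phi_n)^{a+o(1)}$$
almost surely, for a deterministic exponent $a\in(0,g]$.

We do not know the value of $a$. We also do not construct the foliations and orders which the L-space conjecture predicts for $Y_n$, and our argument does not cover walks on the Torelli group.

\paragraph*{Strategy of proofs.}
Lengths of curves are controlled by a distance, so that subadditivity is available from the start. Our first task is to find a substitute for Floer homology. It comes from the following deterministic statement.

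\begin{theo}\label{gluing}
For every closed connected oriented surface $\Sigma$ there are handlebodies $F_1,F_1',\dots,F_m,F_m'$ with boundary $\Sigma$ such that
$$\dim\HF(X\cup -Y)\ \le\ \sum_{i=1}^m\dim\HF(X\cup -F_i)\cdot\dim\HF(F_i'\cup -Y)$$
for all compact connected oriented 3-manifolds $X,Y$ with boundary $\Sigma$.
\end{theo}

Bordered Floer homology \cite{LOT18} gives an inequality of this shape, with ranks of bordered invariants on the right. What matters for us is that only closed manifolds appear in Theorem \ref{gluing}. We prove it by showing that the cobordism map of a suitable Lefschetz fibration vanishes. The idea of combining such a vanishing with iterated exact triangles comes from Seidel's split-generation arguments \cite{Sei}.

Theorem \ref{gluing} yields a submultiplicative norm on $\Mod(S)$, and the numbers $\dim\HF(X\cup_\varphi Y)$ then behave like absolute values of matrix coefficients. Using the immersed curves of Hanselman, Rasmussen and Watson \cite{HRW}, we establish two further features of linear algebra:
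\begin{itemize}
\item a high power of the multitwist about the meridians of $H$ behaves like an operator of rank one;
\item after a bounded random perturbation, a given coefficient of any mapping class is comparable to its norm.
\end{itemize}
The second is modelled on a lemma of Abels, Margulis and Soifer \cite{AMS}. A variant of Gou\"ezel's pivoting technique \cite{Gou} then cuts $\Phi_n$ into linearly many pieces whose contributions multiply. Between consecutive pieces sits a fixed mapping class which contributes much more to $\HF$ than to $H_1$. This produces the exponential gap.

\paragraph*{Structure of the paper.}
Section \ref{sec-background} collects the facts about Floer homology that we use. In Section \ref{sec-gluing} we prove Theorem \ref{gluing} and define the norm. Section \ref{sec-aligned} contains the estimates for products of mapping classes, and Section \ref{sec-random} applies them to random walks.

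\section{Background on Heegaard Floer homology}\label{sec-background}

\subsection{General facts}

All closed 3-manifolds are connected and oriented. We set $r(M):=\dim\HF(M)$. We set $D(M):=|H_1(M;\mathbb Z)|$ if this group is finite, and $D(M):=0$ otherwise. Both functions are insensitive to orientation and multiplicative under connected sum, and $D\le r$ \cite{OS04}. Many of our arguments apply to both of them, and \emph{the letter $p$ will stand for either $D$ or $r$}.

A cobordism $W$ with a $\mathrm{spin}^c$ structure $\ft$ induces a map $F_{W,\ft}$ on $\HF$, which is zero for all but finitely many $\ft$. We put $F_W:=\sum_\ft F_{W,\ft}$. Let $Z$ be a compact oriented 4-manifold with connected boundary. Removing a ball turns $Z$ into a cobordism from $S^3$ to $\partial Z$, and we write $\theta(Z,\ft)\in\HF(\partial Z,\ft|_{\partial Z})$ for the image of the generator of $\HF(S^3)$. These maps depend on a path between basepoints \cite{Zem}. We only use $\theta(Z,\ft)$ for simply connected $Z$, where the path plays no role.

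We need the following results of Ozsv\'ath and Szab\'o \cite{OS03,OS04,OS06}.

\begin{itemize}
\item[(F1)] \emph{Composition.} If $W=W_1\cup W_2$, then $F_{W_2,\ft_2}\circ F_{W_1,\ft_1}$ is the sum of the maps $F_{W,\ft}$ over all $\ft$ which restrict to $\ft_1$ and $\ft_2$.

\item[(F2)] \emph{Connected sum.} The cobordism $(M\times[0,1])\,\natural\,Z$ from $M$ to $M\#\partial Z$ induces the map $x\mapsto x\otimes\sum_\ft\theta(Z,\ft)$.

\item[(F3)] \emph{Exact triangle.} For a knot in $M$ with framing $f$, there is an exact sequence $\HF(M)\to\HF(M_f)\to\HF(M_{f+1})\to\HF(M)$, continuing periodically. The first map is $F_W$, where $W$ is the corresponding 2-handle cobordism.

\item[(F4)] \emph{Grading.} If $\ft|_{\partial Z}$ is torsion, then $\theta(Z,\ft)$ is homogeneous of degree
$$\tfrac14\big(c_1(\ft)^2-2(\chi(Z)-1)-3\sigma(Z)\big).$$

\item[(F5)] \emph{Adjunction.} If $c_1(\s)$ is nonzero on an embedded torus in $M$, then $\HF(M,\s)=0$.

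\item[(F6)] A cobordism with $b_2^+>0$ induces the zero map on $HF^\infty$. For the torsion $\mathrm{spin}^c$ structure on $T^3$, the map $HF^-\to HF^\infty$ is injective.
\end{itemize}

\subsection{Dehn fillings}

Let $M$ be a compact connected oriented 3-manifold whose boundary is a torus. For a slope $\alpha$, let $\ell_\alpha$ be the simple closed curve of that slope in the once-punctured torus $\partial M\smallsetminus\{z\}$. Hanselman, Rasmussen and Watson \cite{HRW} associate to $M$ finitely many primitive closed curves $\gamma_i$ in $\partial M\smallsetminus\{z\}$, carrying local systems of dimensions $n_i\ge1$. The class of each $\gamma_i$ lies in the kernel of $H_1(\partial M)\to H_1(M)$. Their pairing theorem gives
\begin{equation}\label{hrw}
r(M(\alpha))=\sum_i n_i\, i(\gamma_i,\ell_\alpha)+e(\alpha),\qquad 0\le e(\alpha)\le 2\sum_{\gamma_i\simeq\ell_\alpha}n_i .
\end{equation}
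Here $i(\cdot,\cdot)$ is the geometric intersection number in the punctured torus, and the last sum is over the curves homotopic to $\ell_\alpha$.

\begin{lemma}\label{slopes}
Let $(\mathsf m,\mathsf l)$ be a basis of $H_1(\partial M)$. Put $p_k:=p(M(\mathsf m+k\mathsf l))$ for $k\in\mathbb Z$, and $p_\infty:=p(M(\mathsf l))$.
\begin{itemize}
\item[(i)] We have $|p_{k+1}-p_k|\le p_\infty$.
\item[(ii)] If $j\ne k$, then $p_\infty\le p_j+p_k$.
\item[(iii)] If $D_\infty\neq0$, then $|j-k|\,p_\infty\le p_j+p_k$ for all $j,k$, and $D_k=0$ for at most one $k$.
\item[(iv)] Let $j\in\mathbb Z$, and let $K\subseteq\mathbb Z$ be finite. Then $p_j\le(1+2|j-k|)\,p_k$ for all $k\in K$, with at most one exception.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\alpha\mapsto D(M(\alpha))$ is the absolute value of a linear form on $H_1(\partial M)$. This gives (i)--(iii) for $D$. For $r$, assertion (i) follows from (F3).

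Write $\ell_k$ and $\ell_\infty$ for the curves of slopes $\mathsf m+k\mathsf l$ and $\mathsf l$. The curves $\ell_j$ and $\ell_k$ cross $|j-k|$ times. One of the two consistent smoothings of these crossings produces $|j-k|$ disjoint curves of slope $\mathsf l$, each isotopic to $\ell_\infty$ in the punctured torus. Putting a closed curve $\gamma$ in minimal position with $\ell_j$ and $\ell_k$, we get
$$|j-k|\;i(\gamma,\ell_\infty)\le i(\gamma,\ell_j)+i(\gamma,\ell_k).$$
If $D_\infty\ne0$, then $\mathsf l$ is not in the kernel of $H_1(\partial M)\to H_1(M)$. Hence no $\gamma_i$ is homotopic to $\ell_\infty$, and (iii) follows from \eqref{hrw}. In general, a curve $\gamma_i\simeq\ell_\infty$ contributes at most $2n_i$ to $r_\infty$, and contributes $n_i$ to each of $r_j$ and $r_k$. This gives (ii).

For (iv), let $k_0$ minimize $p_k$ over $K$. For every other $k\in K$ we have $p_\infty\le2p_k$ by (ii), and we conclude with (i).
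\end{proof}

\subsection{Fillings of a surface}

A \emph{filling} of a closed connected oriented surface $\Sigma$ is a compact connected oriented 3-manifold with an identification of its boundary with $\Sigma$. For two fillings we write $p(X,Y):=p(X\cup-Y)$. The group $\Mod(\Sigma)$ acts on fillings by changing the identification, and it acts transitively on handlebodies. We have
$$p(X,Y)=p(Y,X)=p(\varphi X,\varphi Y).$$
The manifold $Y_n$ of the introduction is $H\cup-\Phi_nH'$.

A simple closed curve $c\subseteq\Sigma$ is a knot in $X\cup-Y$, framed by $\Sigma$. Let $T_c$ be the Dehn twist about $c$. With a suitable choice of signs, the manifold $X\cup-T_c^kY$ is the Dehn filling of slope $\mathsf m+k\mathsf l$ on the exterior of this knot, where $\mathsf m$ is the meridian and $\mathsf l$ is the framing. So Lemma \ref{slopes} applies to $k\mapsto p(X,T_c^kY)$.

If $c$ is nonseparating, the Dehn filling of slope $\mathsf l$ is $X_c\cup-Y_c$. Here $X_c$ is obtained from $X$ by attaching a 2-handle along $c$. It is a filling of a surface $\Sigma_c$ whose genus is one less than that of $\Sigma$.

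\section{A gluing inequality}\label{sec-gluing}

\subsection{A Lefschetz fibration with vanishing invariant}

In this subsection and the next, $\Sigma$ has genus $g\ge1$. Recall that a Lefschetz fibration over the disk is obtained from $\Sigma\times D^2$ by attaching 2-handles along curves in distinct fibers of the boundary, with framing $-1$ relative to the fibers. We refer to \cite[Chapters 7 and 8]{GS} for the examples used below.

\begin{lemma}\label{vanishing}
There is a simply connected Lefschetz fibration $Z\to D^2$ with fiber $\Sigma$, nonseparating vanishing cycles and boundary $\Sigma\times S^1$, such that
$$\theta_\s:=\sum_{\ft|_{\partial Z}=\s}\theta(Z,\ft)=0$$
for every $\mathrm{spin}^c$ structure $\s$ on $\partial Z$ with $\langle c_1(\s),[\Sigma]\rangle=0$.
\end{lemma}

\begin{proof}
The group $H_2(\Sigma\times S^1)$ is generated by $[\Sigma]$ and by tori. By (F5), among the $\mathrm{spin}^c$ structures with $\langle c_1(\s),[\Sigma]\rangle=0$, only the torsion one $\s_0$ has nonzero Floer homology. So it is enough to consider $\s_0$.

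\medskip\noindent\textbf{Case 1: $g=1$.}
Let $Z$ be the fibration given by the relation $(T_aT_b)^{12}=1$, where $a$ and $b$ meet once. It is the complement of a neighborhood of a regular fiber in an elliptic K3 surface, so $b_2^+(Z)=2$. By (F6), the image in $HF^-(T^3,\s_0)$ of the generator of $HF^-(S^3)$ is zero, for every $\ft$ extending $\s_0$. The class $\theta(Z,\ft)$ is the image of this element under $HF^-\to\HF$, so it vanishes.

\medskip\noindent\textbf{Case 2: $g\ge2$.}
Let $Z_1$ be the fibration given by the hyperelliptic relation
$$(T_1\cdots T_{2g}T_{2g+1}^2T_{2g}\cdots T_1)^2=1,$$
where the $T_i$ are the twists about a chain of $2g+1$ nonseparating curves. It has $8g+4$ vanishing cycles, and it is simply connected. It is the complement of a neighborhood of a regular fiber in $\mathbb{CP}^2\#(4g+5)\overline{\mathbb{CP}}{}^2$, so $\sigma(Z_1)=-(4g+4)$. The closed manifold has $b_2^+=1$, and the fiber represents a nonzero class of square zero. Hence the intersection form of $Z_1$ is negative semidefinite.

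Let $Z_k$ be the fibration given by the $k$-th power of the relation. It is the union of $k$ disjoint copies $Z^{(1)},\dots,Z^{(k)}$ of $Z_1$ and of $\Sigma\times P$, where $P$ is a disk with $k$ holes. The intersection form of $\Sigma\times P$ is zero. Thus
$$\chi(Z_k)=2-2g+k(8g+4),\qquad \sigma(Z_k)=-k(4g+4).$$

Let $\ft$ be a $\mathrm{spin}^c$ structure on $Z_k$ extending $\s_0$. Then $c_1(\ft)$ vanishes on the fiber. Suppose first that $\ft$ is not torsion on some $\partial Z^{(i)}$, and take the least such $i$. Group these structures according to $i$ and to their restrictions to $Z^{(i)}$ and to its complement. By (F1), the sum of the classes $\theta(Z_k,\ft)$ over each group is the image of an element of $\HF(\partial Z^{(i)},\ft|_{\partial Z^{(i)}})$. This group is zero by the first paragraph of the proof.

Suppose now that $\ft$ is torsion on every $\partial Z^{(i)}$. Over $\mathbb Q$, the class $c_1(\ft)$ is then a sum of classes supported in the interiors of the pieces. Therefore $c_1(\ft)^2\le0$. By (F4), the degree of $\theta(Z_k,\ft)$ is at most
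$$\tfrac14\big(-2k(8g+4)+3k(4g+4)+4g-2\big)=-k(g-1)+g-\tfrac12 .$$
The space $\HF(\Sigma\times S^1,\s_0)$ is finite dimensional and does not depend on $k$. So for large $k$ all these classes vanish, and we take $Z:=Z_k$.
\end{proof}

\subsection{Proof of the gluing inequality}

\begin{lemma}\label{pinch}
There are nonseparating curves $a_1,\dots,a_m$ on $\Sigma$ and mapping classes $w_1,\dots,w_m$ such that for all fillings $X,Y$ of $\Sigma$,
$$r(X,Y)\le\sum_{i=1}^m r\big((w_iX)_{a_i},Y_{a_i}\big).$$
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_m$ be the vanishing cycles of the fibration $Z$ of Lemma \ref{vanishing}. Place them in $M:=X\cup-Y$ on parallel copies of $\Sigma$, each one closer to $Y$ than the previous one. Attach 2-handles to $M\times[0,1]$ along these curves, with framing $-1$ relative to $\Sigma$. We get a cobordism $W$, and by (F1) we have $F_W=f_m\circ\dots\circ f_1$, where $f_i$ is the map of the $i$-th handle.

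After the first $i-1$ surgeries the manifold is $w_iX\cup-Y$, where $w_i$ is a product of twists about $a_1,\dots,a_{i-1}$. By (F3), the kernel of $f_i$ has dimension at most $r((w_iX)_{a_i},Y_{a_i})$. Since $\dim\ker F_W\le\sum_i\dim\ker f_i$, it suffices to show that $F_W=0$.

The interior of $W$ contains a copy of $Z$, whose fiber is parallel to $\Sigma$. This fiber bounds $X$, so it is null-homologous in $W$. Joining $Z$ to a collar of $M$ by a tube, we write $W=W_1\cup W_2$ with $W_1=(M\times[0,1])\,\natural\,Z$. By (F1) and (F2),
$$F_W(x)=\sum_\s F_{W_2}(x\otimes\theta_\s).$$
A term of this sum can be nonzero only if $\s$ extends over $W$. This forces $\langle c_1(\s),[\Sigma]\rangle=0$, and then $\theta_\s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluing}]
We use induction on the genus. If $\Sigma$ is a sphere, then $X\cup-Y$ is the connected sum of the two manifolds obtained by capping off $X$ and $-Y$, and equality holds with one term.

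In positive genus, apply Lemma \ref{pinch}, and then the induction hypothesis to each surface $\Sigma_{a_i}$. This bounds $r(X,Y)$ by a sum of products
$$r\big((w_iX)_{a_i},F\big)\cdot r\big(F',Y_{a_i}\big),$$
where $F$ and $F'$ are handlebodies with boundary $\Sigma_{a_i}$ that do not depend on $X$ and $Y$. The 2-handle attached along $a_i$ may be viewed as a 1-handle attached to $F$. This gives a handlebody $\widetilde F$ with boundary $\Sigma$, and similarly $\widetilde F'$. The product above equals $r(X,w_i^{-1}\widetilde F)\cdot r(\widetilde F',Y)$.
\end{proof}

\subsection{A norm on the mapping class group}

We return to the surface $S$, of genus $g\ge2$. From now on all fillings are handlebodies. Given a finite list $\F$ of handlebodies, with repetitions allowed, we set
$$N_p(X):=\sum_{F\in\F}p(F,X),\qquad \|\varphi\|_p:=\sum_{F\in\F}N_p(\varphi F).$$

\begin{lemma}\label{list}
There is a list $\F$, containing $H$, such that $p(X,Y)\le N_p(X)N_p(Y)$ for all handlebodies $X,Y$ and both choices of $p$.
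\end{lemma}

\begin{proof}
For $r$ this follows from Theorem \ref{gluing}, and it remains true when the list is enlarged.

Let $\omega_X\in\Lambda^gH_1(S;\mathbb R)$ be the wedge product of the classes of a meridian system of $X$. Then $D(X,Y)=|\omega_X\wedge\omega_Y|$. Let $V$ be the span of all the $\omega_X$, divided by the radical of the wedge pairing on this span. Enlarge $\F$ so that the $\omega_F$ span $V$. Then $N_D$ is the restriction of a norm on $V$, so the inequality holds for $D$ up to a multiplicative constant. Repeating the list sufficiently many times removes the constant.
\end{proof}

We fix such a list, and drop the index $p$ when a statement holds for both choices. By symmetry and invariance of $p$ we have $\|\varphi^{-1}\|=\|\varphi\|$. Lemma \ref{list} gives $N(\varphi X)=\sum_Fp(\varphi^{-1}F,X)\le\|\varphi\|\,N(X)$. Consequently
\begin{equation}\label{submult}
\|\varphi\varphi'\|\le\|\varphi\|\,\|\varphi'\|,\qquad p(X,\varphi Y)\le N(X)\,\|\varphi\|\,N(Y).
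\end{equation}
Every handlebody belongs to a Heegaard splitting of $S^3$, so $N(X)\ge1$ and $\|\varphi\|\ge1$. We also have $N(\varphi H)\le\|\varphi\|$, as well as $N_D\le N_r$ and $\|\cdot\|_D\le\|\cdot\|_r$.

Finally, $\|\varphi^j\|_r$ is a sum of finitely many terms $r(F,\varphi^jF')$. Together with \eqref{submult}, this shows that
\begin{equation}\label{gelfand}
\lambda_{HF}(\varphi)=\lim_{j\to+\infty}\|\varphi^j\|_r^{1/j}\le\|\varphi\|_r .
\end{equation}

\section{Products of aligned mapping classes}\label{sec-aligned}

Let $c_1,\dots,c_g$ be a meridian system of $H$, and let $T:=T_{c_1}\cdots T_{c_g}$.

\subsection{High powers of $T$ have almost rank one}

\begin{prop}\label{rank-one}
There is a constant $A\ge1$ such that for all $k\ge1$ and all handlebodies $X,Y$, we have $\|T^k\|\le Ak^g$ and
$$p(X,T^kY)\le k^g\,p(X,H)\,p(H,Y)+Ak^{g-1}N(X)N(Y).$$
If $D(X,H)$ and $D(H,Y)$ are nonzero, then also
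$$p(X,T^kY)\ge k^g\,p(X,H)\,p(H,Y)-Ak^{g-1}N(X)N(Y).$$
\end{prop}

\begin{proof}
For $\mathbf k\in(\mathbb Z\cup\{\infty\})^g$, let $p[\mathbf k]$ be the value of $p$ on the corresponding Dehn filling of the link $c_1\cup\dots\cup c_g\subseteq X\cup-Y$. Lemma \ref{slopes} applies in each coordinate, and $p[k,\dots,k]=p(X,T^kY)$. The filling $(\infty,\dots,\infty)$ is the connected sum of $X\cup-H$ and $H\cup-Y$. Hence
$$p[\infty,\dots,\infty]=p(X,H)\,p(H,Y).$$

Let $B$ be the sum of the $p[\mathbf k]$ over $\mathbf k\in\{0,1\}^g$. By \eqref{submult}, $B$ is at most a constant times $N(X)N(Y)$. By Lemma \ref{slopes}(ii), we have $p[\mathbf k]\le B$ for all $\mathbf k\in\{0,\infty\}^g$. Lemma \ref{slopes}(i) then gives
$$p[k,\dots,k]\le k^g\,p[\infty,\dots,\infty]+2^gk^{g-1}B.$$
This is the upper bound, and it implies the bound on $\|T^k\|$. In the same way,
\begin{equation}\label{mixed}
p[\mathbf k]\le(k+2)^jB
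\end{equation}
whenever all entries of $\mathbf k$ lie in $\{0,\dots,k+1\}\cup\{\infty\}$ and at most $j$ of them differ from $0$ and $\infty$.

Assume now that $D[\infty,\dots,\infty]\ne0$. By Lemma \ref{slopes}(iii), we can successively choose $k_1,\dots,k_g\in\{k,k+1\}$ so that $D[k_1,\dots,k_j,\infty,\dots,\infty]\ne0$ for every $j$. Put $x_j:=p[k_1,\dots,k_j,\infty,\dots,\infty]$. Apply Lemma \ref{slopes}(iii) in the $j$-th coordinate, to the values $0$ and $k_j$. With \eqref{mixed}, it gives
$$x_j\ge kx_{j-1}-(k+2)^{j-1}B .$$
Therefore $x_g\ge k^gx_0-g(k+2)^{g-1}B$. By Lemma \ref{slopes}(i) and \eqref{mixed}, replacing an entry $k+1$ by $k$ changes $p$ by at most $(k+2)^{g-1}B$. The lower bound follows.
\end{proof}

\begin{de}\textbf{(Alignment)}
Let $\epsilon\in(0,1)$. A handlebody $Y$ is \emph{$\epsilon$-good} if $p(H,Y)\ge\epsilon N_p(Y)$ for both choices of $p$. A mapping class $h$ is \emph{$\epsilon$-aligned} if $p(H,hH)\ge\epsilon\|h\|_p$ for both choices of $p$.
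\end{de}

If $Y$ is good, then $D(H,Y)\ge 1$. If $h$ is $\epsilon$-aligned, then $hH$ and $h^{-1}H$ are $\epsilon$-good.

\begin{prop}\label{product}
Let $k\ge8A/\epsilon^2$ and $m\ge 1$. Let $X,Y$ be $\epsilon$-good, and let $h_1,\dots,h_{m-1}$ be $\epsilon$-aligned. Then
$$p\big(X,T^kh_1T^k\cdots h_{m-1}T^kY\big)\ \ge\ \Big(\frac{k^g}2\Big)^m p(X,H)\,p(H,Y)\prod_{i=1}^{m-1}p(H,h_iH).$$
\end{prop}

\begin{proof}
Let $X'$ be $\epsilon$-good and let $Y'$ be $\frac\epsilon4$-good. The lower bound of Proposition \ref{rank-one} gives
\begin{equation}\label{step}
p(X',T^kY')\ge\Big(1-\frac{4A}{k\epsilon^2}\Big)k^g\,p(X',H)\,p(H,Y')\ge\frac{k^g}2\,p(X',H)\,p(H,Y').
\end{equation}

Let $h$ be $\epsilon$-aligned. Taking $X'=h^{-1}H$, we get
$$p(H,hT^kY')\ge\frac{k^g}2\,p(H,hH)\,p(H,Y')\ge\frac{\epsilon k^g}2\,\|h\|\,p(H,Y').$$
On the other hand, we sum the upper bound of Proposition \ref{rank-one} over the handlebodies $h^{-1}F$ with $F\in\F$. This gives
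$$N(hT^kY')\le k^g\|h\|\,p(H,Y')+Ak^{g-1}\|h\|\,N(Y')\le2k^g\|h\|\,p(H,Y').$$
So $hT^kY'$ is again $\frac\epsilon4$-good. We can therefore iterate, starting from $Y'=Y$ and using $h_{m-1},\dots,h_1$ in turn. A last application of \eqref{step}, with $X'=X$, finishes the proof.
\end{proof}

\subsection{Bounded random perturbations are aligned}

Fix $q\ge1$, and let $\Gamma\subseteq\Mod(S)$ be the subgroup generated by the $q$-th powers of all Dehn twists.

\begin{lemma}\label{perturb}
For every $\eta\in(0,1)$ there are $\epsilon\in(0,1)$ and a finitely supported probability measure $\beta$ on $\Gamma$ with the following property. Let $v$ and $u^{-1}$ be independent with law $\beta$. Then for every $\varphi\in\Mod(S)$ and all handlebodies $X,Y$, with probability at least $1-\eta$, the element $v\varphi u$ is $\epsilon$-aligned and the handlebodies $u^{-1}X$ and $vY$ are $\epsilon$-good.
\end{lemma}

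\begin{proof}
\textbf{Step 1: handlebodies.}
Dehn twists generate $\Mod(S)$. Concatenating words, we find curves $e_1,\dots,e_m$ with the following property. Put
$$v(\mathbf k):=T_{e_1}^{k_1}\cdots T_{e_m}^{k_m}.$$
Then every $F\in\F$ equals $v(\mathbf j)^{-1}H$ for some $\mathbf j=\mathbf j(F)\in\mathbb Z^m$.

Let $K\ge10m/\eta$ be an integer, and let $\beta$ be the law of $v(\mathbf k)$ when the $k_i$ are independent and uniform in $\{q,2q,\dots,Kq\}$. Let $R$ be the maximum of $\|\cdot\|_r$ on the support of $\beta$. Note that multiplying by an element of this support, or by its inverse, changes $N$ and $\|\cdot\|$ by a factor of at most $R$.

Fix $Y$ and $p$, and choose $F\in\F$ with $p(F,Y)\ge N(Y)/|\F|$. The function $f(\mathbf k):=p(H,v(\mathbf k)Y)$ satisfies $f(\mathbf j(F))=p(F,Y)$. Replace the coordinates of $\mathbf j(F)$ by the random integers $k_1,\dots,k_m$, one at a time. By Lemma \ref{slopes}(iv), outside an event of probability $1/K$, each replacement divides $f$ by at most a constant independent of $Y$.

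We do this for both choices of $p$. We obtain $\epsilon_0\in(0,1)$ such that for every $Y$, the handlebody $vY$ is $\epsilon_0$-good with probability at least $1-2m/K\ge1-\eta/5$.

\medskip\noindent\textbf{Step 2: mapping classes.}
Fix $p$, and choose $F\in\F$ with $N(\varphi^{-1}F)\ge\|\varphi\|/|\F|$. If $u^{-1}\varphi^{-1}F$ is $\epsilon_0$-good, then
$$N(\varphi uH)\ge p(F,\varphi uH)=p(H,u^{-1}\varphi^{-1}F)\ge\frac{\epsilon_0\|\varphi\|}{R\,|\F|}.$$
If moreover $v\varphi uH$ is $\epsilon_0$-good, then
$$p(H,v\varphi uH)\ge\frac{\epsilon_0}R\,N(\varphi uH)\ge\frac{\epsilon_0^2}{R^4|\F|}\,\|v\varphi u\|.$$
Altogether we need five handlebodies to be $\epsilon_0$-good: $u^{-1}\varphi^{-1}F$ for the two choices of $p$, then $v\varphi uH$, $u^{-1}X$ and $vY$. Each fails with probability at most $\eta/5$, by Step 1 and independence. We take $\epsilon:=\epsilon_0^2/(R^4|\F|)$.
\end{proof}

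\begin{lemma}\label{gain}
Let $\epsilon$ be given by Lemma \ref{perturb}, for some $\eta$. There is an $\epsilon$-aligned element $\psi\in\Gamma$ such that
$$r(H,\psi H)\ge8A^2\epsilon^{-1}\|\psi\|_D.$$
\end{lemma}

\begin{proof}
The trefoil is a fibered knot of genus one. It therefore lies on a genus two Heegaard surface of $S^3$ as a separating curve $s$, and the surface framing is the Seifert framing. After stabilizing, we may assume that this surface is $S$.

Regluing by $T_s^j$, with $j\ge 1$, gives a Brieskorn sphere $\Sigma(2,3,6j\pm1)$, whose Floer homology has dimension $2j\pm1$ \cite{OS03}. By \eqref{submult}, $\|T_s^j\|_r$ tends to infinity. On the other hand, $T_s$ acts trivially on $H_1(S)$, so $\|T_s^j\|_D$ does not depend on $j$.

By Lemma \ref{perturb}, for each $j$ there are $u^{-1}$ and $v$ in the support of $\beta$ such that $\psi_j:=vT_s^{qj}u$ is $\epsilon$-aligned. The norms $\|\psi_j\|_D$ are bounded, whereas $r(H,\psi_jH)\ge\epsilon R^{-2}\|T_s^{qj}\|_r$ tends to infinity.
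\end{proof}

\section{Spectral theorem for random Heegaard splittings}\label{sec-random}

Let $\mu$ be admissible, and choose $\ell_0\ge1$ with $\mu^{*\ell_0}(1)>0$. The supports of the measures $\mu^{*j\ell_0}$ increase with $j$. Their union is a semigroup which contains the $\ell_0$-th power of every element of a finite index subgroup. So we can choose $q$ in such a way that this union contains $\Gamma$. Every finite subset of $\Gamma$ then lies in the support of a single convolution power of $\mu$.

\subsection{Typical sample paths split into aligned pieces.}

\begin{prop}\label{split}
Let $\delta\in(0,\frac1{10})$, and let $\epsilon$ and $\beta$ be given by Lemma \ref{perturb} for $\eta:=8^{-2/\delta}$. Let $b\in\Gamma$. For every small enough $\kappa>0$ there is $c>0$ such that for all large $n$, with probability at least $1-e^{-cn}$, one can write
$$\Phi_n=h_0\,b\,h_1\,b\cdots b\,h_m$$
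with the following properties.
\begin{itemize}
\item[(i)] We have $cn\le m\le2\kappa n$.
\item[(ii)] The elements $h_1,\dots,h_{m-1}$ and $h_mh_0$ are $\epsilon$-aligned. The handlebodies $h_0^{-1}H$ and $h_mH'$ are $\epsilon$-good.
\item[(iii)] We have $h_0=\Phi_tu$ and $h_m=v\Phi_{t'}^{-1}\Phi_n$, where $t\le9\delta n$ and $t'\ge(1-9\delta)n$, and where $u^{-1}$ and $v$ lie in the support of $\beta$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: marking blocks.}
Let $\nu$ be the law of $ubv$, where $u^{-1}$ and $v$ are independent with law $\beta$. There is $\ell\ge1$ such that $\mu^{*\ell}\ge\kappa\nu$ for all small $\kappa$.

Group the first $n$ increments into $J:=\lfloor n/\ell\rfloor$ blocks of length $\ell$, followed by a remainder. On an enlarged probability space, we may assume that each block is independently \emph{marked} with probability $\kappa$. We may also assume that the product of the $i$-th marked block is $u_ibv_i$. Given the marks and all unmarked increments, the variables $u_i^{-1}$ and $v_i$ are independent with law $\beta$.

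Let $m_0$ be the number of marked blocks. Outside an event of exponentially small probability, the following two statements hold:
\begin{itemize}
\item we have $\kappa J/2\le m_0\le2\kappa J$;
\item the first $\lfloor8\delta J\rfloor$ blocks, and the last $\lfloor8\delta J\rfloor$ blocks, each contain at least $4\delta\kappa J\ge2\delta m_0$ marked blocks.
\end{itemize}
We condition on marks with these properties, and on all unmarked increments.

\medskip\noindent\textbf{Step 2: erasing marks.}
Close up the word into a circle, by identifying time $n$ with time $0$. We will erase some marks. An erased block stays in the word, but is no longer used to cut it.

A \emph{gap} is the part of the circle between the letters $b$ of two consecutive remaining marks $i$ and $j$. Its product has the form $v_i\varphi u_j$, where $\varphi$ involves only unmarked increments and erased blocks. We say that a gap \emph{passes} if this product is $\epsilon$-aligned.

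The gap which contains time $0$ is subject to an additional requirement. Write $\varphi=\varphi'\varphi''$ by cutting at time $0$. We require that $v_i\varphi'H'$ and $u_j^{-1}\varphi''^{-1}H$ be $\epsilon$-good.

By Lemma \ref{perturb}, once all variables other than $v_i$ and $u_j$ are fixed, a gap fails with probability at most $\eta$.

Initially all $m_0$ gaps are untested. Repeatedly test the first untested gap, in the order of left endpoints. If it fails, erase its two endpoints, so that it merges with its two neighbors into one new untested gap. Stop when all gaps have passed, or when there have been $f:=\lceil\delta m_0/2\rceil$ failures. For large $n$, at least three marks remain throughout.

\medskip\noindent\textbf{Step 3: few marks are erased.}
Each failure creates one gap, so there are at most $2m_0$ tests. There are thus at most $2^{2m_0+1}$ possible sequences of outcomes, and such a sequence determines which gaps were tested.

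Fix a sequence with $f$ failures. The failure of a gap with endpoints $i,j$ is an event which involves only $v_i$, $u_j$ and the variables of marks erased earlier. In particular, $v_i$ and $u_j$ are not involved in any earlier failure. Conditioning successively, and ignoring the tests that pass, we see that the sequence has probability at most $\eta^f$. So the probability of reaching $f$ failures is at most
$$2^{2m_0+1}\eta^{\delta m_0/2}=2^{1-m_0}.$$

Outside this event, fewer than $\delta m_0$ marks are erased and all the final gaps pass. Cutting $\Phi_n$ at the remaining marks gives (i) and (ii). By Step 1, some mark remains among the first $\lfloor8\delta J\rfloor$ blocks, and some mark remains among the last $\lfloor8\delta J\rfloor$ blocks. This gives (iii).
\end{proof}

\subsection{End of the proofs}

Fix $\delta\in(0,\frac1{10})$, and let $\epsilon$ be as in Proposition \ref{split}. Let $\psi$ be given by Lemma \ref{gain}, and let $k\ge8A/\epsilon^2$ be a multiple of $q$. We apply Proposition \ref{split} to
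$$b:=T^k\psi T^k.$$
On the event described there, put $X:=h_0^{-1}H$ and $Y:=h_mH'$, and set
$$\Pi_p:=p(X,H)\,p(H,Y)\prod_{i=1}^{m-1}p(H,h_iH).$$
We have $p(Y_n)=p(X,bh_1b\cdots h_{m-1}bY)$. This word contains $2m$ factors $T^k$, separated by $\epsilon$-aligned elements. Proposition \ref{product} gives
\begin{equation}\label{lower}
p(Y_n)\ \ge\ \Big(\frac{k^{2g}\,p(H,\psi H)}4\Big)^m\,\Pi_p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Any fixed value of $\delta$ will do. For $p=D$, inequality \eqref{lower} shows that $D(Y_n)\ne0$, so $Y_n$ is a rational homology sphere. By \eqref{submult} and Proposition \ref{rank-one},
$$D(Y_n)\le N_D(X)\,N_D(Y)\,\big(A^2k^{2g}\|\psi\|_D\big)^m\prod_{i=1}^{m-1}\|h_i\|_D .$$
We bound $N_D$ and $\|h_i\|_D$ by $N_r$ and $\|h_i\|_r$, and use Proposition \ref{split}(ii). This gives
$$D(Y_n)\le\epsilon^{-(m+1)}\big(A^2k^{2g}\|\psi\|_D\big)^m\,\Pi_r .$$
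Comparing with \eqref{lower} for $p=r$, and using the choice of $\psi$, we obtain
$$\frac{r(Y_n)}{D(Y_n)}\ \ge\ \epsilon\left(\frac{\epsilon\,r(H,\psi H)}{4A^2\|\psi\|_D}\right)^m\ \ge\ \epsilon\,2^m .$$
Since $m\ge cn$, this proves the first assertion, with a smaller constant $c$. The second follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
By \eqref{submult}, the function $\log\|\cdot\|_p$ is nonnegative, subadditive, and bounded by a constant times $1$ plus the word length. So $E:=\int\log\|s\|_r\,d\mu(s)$ is finite. By Kingman's theorem \cite{Kin}, $\frac1n\log\|\Phi_n\|_p$ converges almost surely to a constant $L_p\ge0$. We set $L_H:=L_D$ and $L_{HF}:=L_r$.

By \eqref{submult} and \eqref{gelfand}, the three sequences in the statement have upper limits at most the announced values. We turn to the lower limits.

Let $\rho:=\epsilon^2/(4A^2)$. This number does not depend on $\kappa$, so we may choose $\kappa$ with $2\kappa\log(1/\rho)\le\delta$. Set
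$$Q_p:=\Big(\frac{k^{2g}\,p(H,\psi H)}4\Big)^m\prod_{i=1}^{m-1}p(H,h_iH).$$
The elements $\psi$ and $h_i$ are $\epsilon$-aligned, and $\|T^k\|\le Ak^g$. Therefore
\begin{equation}\label{Q}
Q_p\ \ge\ \rho^m\,\|b\|^m\prod_{i=1}^{m-1}\|h_i\|\ \ge\ e^{-\delta n}\,\frac{\|\Phi_n\|}{\|h_0\|\,\|h_m\|}.
\end{equation}
As $p(X,H)$ and $p(H,Y)$ are at least $1$, inequality \eqref{lower} gives $p(Y_n)\ge Q_p$.

We claim that also $\lambda_{HF}(\Phi_n)\ge Q_r$. Indeed, $\Phi_n$ is conjugate to
$$w:=(\psi T^kh_1T^k)\cdots(\psi T^kh_{m-1}T^k)\,(\psi T^kh_mh_0T^k).$$
For $j\ge1$, the word $w^j\psi$ alternates between $\epsilon$-aligned elements and factors $T^k$, and it begins and ends with $\psi$. Apply Proposition \ref{product} with the good handlebodies $\psi^{-1}H$ and $\psi H$, and use $r(H,h_mh_0H)\ge1$. We get $r(H,w^j\psi H)\ge Q_r^{\,j}$ for all $j$, which proves the claim.

By the Borel--Cantelli lemma, almost surely the splitting of Proposition \ref{split} exists for all large $n$. Property (iii) and the strong law of large numbers show that almost surely
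$$\log\|h_0\|+\log\|h_m\|\le(18\delta E+o(1))\,n .$$
By \eqref{Q}, the lower limit of $\frac1n\log p(Y_n)$ is at least $L_p-\delta-18\delta E$. The same bound holds for $\frac1n\log\lambda_{HF}(\Phi_n)$, with $p=r$. Letting $\delta$ tend to $0$ along a sequence, we obtain the three limits. Theorem \ref{main} then gives $L_H<L_{HF}$.

It remains to bound $L_{HF}$ from above. Let $y_0$ be a point of Teichm\"uller space, and let $d_n$ be the Teichm\"uller distance from $y_0$ to $\Phi_ny_0$. Extremal lengths at these two points differ by a factor of at most $e^{2d_n}$. The square of an intersection number is at most the product of the two extremal lengths. Hence fixed meridians of $H$ meet the $\Phi_n$-images of fixed meridians of $H'$ at most $Ce^{d_n}$ times, for a constant $C$.

So $Y_n$ has a Heegaard diagram with at most $g!\,C^ge^{gd_n}$ generators. This diagram is admissible as soon as $Y_n$ is a rational homology sphere. Since $d_n/n$ converges to $\log\lambda$, we get $L_{HF}\le g\log\lambda$.
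\end{proof}

\end{document}
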